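# Parabolic and near-parabolic renormalizations with one critical point of any local degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $d\ge2$ we construct a class of holomorphic maps with exactly one critical point, of local degree $d$, which is invariant under parabolic and near-parabolic renormalizations with a gain of domain. The model map is a Weierstrass elementary factor, and the proof uses no computer. We prove that the corresponding statement is false for $d=\infty$. We also construct modified invariant classes for all $2\le d\le\infty$, with a high type constant independent of $d$.

## 1. Introduction

A fixed point of a holomorphic map is *1-parabolic* if its multiplier is $1$, and *non-degenerate* if moreover the second derivative there is not zero. Its perturbations are studied through Fatou coordinates and horn maps [DH84, Lav89, Shi00]. Shishikura [Shi98] turned the horn map into a renormalization operator and found a class of branched coverings that it preserves. That class does not survive a perturbation of the multiplier. Inou and Shishikura [IS08] overcame this by prescribing only a relatively compact part of the covering structure. Their maps have exactly one critical point, which is simple.

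Two extensions to higher local degree $d$ are known. Yang [Yan15] built a class with exactly one critical point for $d=3$. His proof, like that of [IS08], rests on inequalities checked by computer. Chéritat [Che22] treated every finite $d$ by a soft argument, but he prescribes almost all of the covering structure. His maps therefore carry additional critical points, and his classes are smaller.

To our knowledge, no class with a single critical point was known for $d\ge4$, and no class invariant under near-parabolic renormalization was known for $d=\infty$.

### 1.1. The invariant class and the main result

**Definition.** Let $P$ be holomorphic on a domain $V\ni0$, with a simple zero at $0$. A map $\varphi:V\to\mathbb C$ is *normalized* if it is univalent, $\varphi(0)=0$ and $\varphi'(0)=P'(0)$. Put
$$\mathcal F(P,V)=\{P\circ\varphi^{-1}:\ \varphi \text{ is normalized on } V\}.$$

Our model is the entire function
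$$P_d(z)=z\exp\sum_{k=1}^{d-1}\frac{(1-z)^k}{k},\qquad \frac{P_d'(z)}{P_d(z)}=\frac{(1-z)^{d-1}}{z}.$$
Its only critical point is $1$, with local degree $d$ and critical value $1$.

Let $\mathcal A(\alpha_*)=\{0\}\cup\{0<|\alpha|<\alpha_*,\ |\arg\alpha|<\pi/4\}$. We write $\mathcal R_0$ for parabolic renormalization and $\mathcal R_\alpha$ for near-parabolic renormalization in the fiber direction (see §2.1).

**Main Theorem.** *For every integer $d\ge2$ there are Jordan domains $V\Subset V'\subset\mathbb C$ containing $0$ and $1$, and a number $\alpha_*>0$, such that*
$$\mathcal R_\alpha\big(\mathcal F(P_d,V)\big)\subset\mathcal F(P_d,V')\qquad\text{for all }\alpha\in\mathcal A(\alpha_*).$$
*Every $f\in\mathcal F_d:=\mathcal F(P_d,V)$ has exactly one critical point, of local degree $d$, and satisfies $|f''(0)+1|\le0.55$.*

**Corollary.** *The operator $\mathcal R_0$ has a unique fixed point in $\mathcal F_d$. All its orbits converge to this point at a uniform exponential rate.*

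The range $2\le d<\infty$ is optimal. For $d=\infty$ the critical value becomes an asymptotic value. The covering structure is then that of $q_\infty=\mathcal R_0(1-e^{-z})$ on its maximal domain $\mathcal U_\infty$.

**Theorem 1.1.** *There are no simply connected domains $0\in V\Subset V'\subset\mathcal U_\infty$ such that $\mathcal R_0$ is defined on $\mathcal F(q_\infty,V)$ and maps it into $\mathcal F(q_\infty,V')$.*

Invariance can be recovered at $d=\infty$ by replacing relative compactness with a bound near the singular point. The resulting classes $\mathcal G_d$ are defined in §3.

**Theorem 1.2.** *There is an absolute constant $\alpha_*>0$ such that, for every $2\le d\le\infty$, the class $\mathcal G_d$ is non-empty and $\mathcal R_\alpha(\mathcal G_d)\subset\mathcal G_d$ for all $\alpha\in\mathcal A(\alpha_*)$. If $d<\infty$, some iterate of $\mathcal R_0$ maps $\mathcal F_d$ into $\mathcal G_d$. The maps in $\mathcal G_\infty$ have no critical point and have a logarithmic singularity over $1$.*

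### 1.2. Applications and related work

All our classes are symmetric under complex conjugation, which handles the sector $|\arg(-\alpha)|<\pi/4$ as in [IS08]. So near-parabolic renormalization can be iterated indefinitely on $h(e^{2\pi i\alpha}z)$ when $h$ is in one of them and $\alpha$ is irrational of sufficiently high type. The class $\mathcal F_d$ contains the parabolic renormalization of the 1-parabolic unicritical polynomial of degree $d$. It also contains Chéritat's classes once these prescribe enough structure (see §10).

Kapiamba [Kap22] extended Chéritat's construction to other roots of unity. Zhang [Zha22] studied the models $z(1+z)^m$, whose free critical point is simple. Chéritat and Roesch [CR25] found multicritical classes for parabolic renormalization. The pseudo-Siegel bounds of [DL22, DLZ26] control renormalizations of neutral polynomials without any high type condition, by different methods.

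From [IS08] we take the use of distortion theorems near the parabolic point and the lifting of an inverse branch to a Riemann surface. From [Che22] we take the idea that the domain lost in one step is far smaller than the domain gained. The model and the pull-back construction of §7 appear to be new.

**Notations.** We write $\operatorname{Exp}(\omega)=e^{2\pi i\omega}$ and $w(\omega)=8/\operatorname{Exp}(\omega)$. A constant is *absolute* if it depends on nothing, in particular not on $d$.

## 2. Parabolic renormalization and preliminaries of $P$

### 2.1. Fatou coordinates and horn maps

Let $f$ have a non-degenerate 1-parabolic point at $0$ which attracts the orbit of $1$. In the coordinate $w=8/z$ it becomes $F(w)=w+a+O(1/w)$ with $a\ne0$. We use the following standard facts ([Shi00], [IS08, §§1–2]; see also [Kap22, §§1–2]).

**Theorem 2.1.** *For all large $L$, uniformly over compact families of such maps, the following hold.*

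(a) *On $\Pi=\{\operatorname{Re}\omega\ge L\}\cup\{|\operatorname{Im}\omega|\ge L\}$ there is a holomorphic map $\chi$ with*
$$\chi(\omega+1)=F(\chi(\omega)),\qquad \Big|\frac{\chi(\omega)}{a\omega}-1\Big|<\frac1{10},\qquad \chi(k+1)=F^k(8)\ \text{ for integers }k\ge L.$$
*It is injective on $\{\operatorname{Re}\omega\ge L\}$, where its inverse is the attracting Fatou coordinate $\Phi_{attr}$.*

(b) *The petal $\mathcal P=\{\operatorname{Re}(w/a)<-L\}$ is invariant under the local inverse of $F$, and every backward orbit tending to $\infty$ enters it. It carries a univalent Fatou coordinate $\Phi_{rep}$.*

(c) *The map $G(\omega)=\Phi_{rep}(\chi(\omega-n))+n$, with $n$ large, is univalent on $\{\operatorname{Im}\omega>L\}$ and commutes with $\omega\mapsto\omega+1$. We normalize $\Phi_{rep}$ so that $G(\omega)-\omega\to0$ as $\operatorname{Im}\omega\to+\infty$. All these objects depend continuously and holomorphically on $f$.*

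(d) *Let $h$ range over such a compact family, and let $f(z)=h(e^{2\pi i\alpha}z)$ with $\alpha\to0$ and $|\arg\alpha|<\pi/4$. Then $\chi$, $\Phi_{rep}$ and $G$ are defined for $f$ and converge to those of $h$, uniformly in $h$. For $\chi$ and $\Phi_{rep}$, convergence, injectivity and the identities above hold on any prescribed compact set. The map $G$ converges uniformly, and remains univalent, periodic and normalized on the whole half-plane.*

The *horn map* is $E_f=G^{-1}$. It extends along orbits by $E_f(\Phi_{rep}(w))=\Phi_{attr}(F^n(w))-n$. For $f(z)=h(e^{2\pi i\alpha}z)$, including $\alpha=0$, put
$$\mathcal R_\alpha h=\operatorname{Exp}\circ E_f\circ\operatorname{Exp}^{-1}.$$
For $\alpha\neq0$, the near-parabolic renormalization of $f$ is $z\mapsto\mathcal R_\alpha h(e^{-2\pi i/\alpha}z)$, up to linear conjugacy.

### 2.2. Preliminaries of $P$

Let $I_n=n+i[0,\infty)$, $\Lambda=\mathbb C\setminus\bigcup_{n\in\mathbb Z}I_n$ and $\Lambda_0=\Lambda\cup I_0$. Define
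$$W=\{s:s^d\in\Lambda_0\},\ Z(s)=s^d\quad(d<\infty),\qquad W=\{s:e^s\in\Lambda_0\},\ Z(s)=e^s\quad(d=\infty).$$
The domain $W$ is simply connected. We call the components of $Z^{-1}(\Lambda)$ *combs*; each is mapped conformally onto $\Lambda$. Fix a lift $\gamma$ of $I_0\setminus\{0\}$. Let $C$ and $C'$ be the combs adjacent to $\gamma$ on its left and on its right.

Take formal translates $W+n$, $n\in\mathbb Z$, with $Z(\xi+n)=Z(\xi)+n$. Glue $C'+n$ to $C+n+1$ by identifying points with the same value of $Z$. The result is a simply connected surface $\widetilde S$ with a translation $\xi\mapsto\xi+1$. In it, $W\cap(W+1)=C'=C+1$ and $W\cap(W+n)=\emptyset$ for $|n|\ge2$.

The translates of $\gamma$ and of $\{\xi\in C:-1<\operatorname{Re}Z<0,\ \operatorname{Im}Z>0\}$ form a domain $U$, which $Z$ maps conformally onto the upper half-plane. Filling in the puncture of $U/\mathbb Z$ gives a simply connected surface and a map
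$$S=(\widetilde S/\mathbb Z)\cup\{0\},\qquad P=\operatorname{Exp}\circ Z:S\to\mathbb C .$$
If $d<\infty$, then $P$ has exactly one critical point. If $d=\infty$, it has none, and it has a logarithmic singularity over $1$.

**Lemma 2.2.** *If $d<\infty$, then $S$ embeds conformally in $\mathbb C$ so that $P$ becomes $P_d$.*

*Proof.* Put $\widehat Z(\xi)=\int_0^\xi(1-e^{2\pi it})^{d-1}dt$. Then $P_d\circ\operatorname{Exp}=\operatorname{Exp}\circ\widehat Z$ and $\widehat Z(\xi+1)=\widehat Z(\xi)+1$. The critical points are the integers; they are fixed and have local degree $d$. The metric $|d\widehat Z|$ is complete, so $\widehat Z$ is a branched covering.

Hence the component of $\widehat Z^{-1}(\Lambda_0)$ containing $0$ is a copy of $W$, in which we take $\gamma=i(0,\infty)$. The component of $\{\operatorname{Im}\widehat Z>0\}$ containing $\gamma$ contains a half-plane, so it is translation invariant. Thus $C'=C+1$ in $\mathbb C$, and we obtain a map $\widetilde S\to\mathbb C$ commuting with translations.

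To prove injectivity it suffices to show that distinct combs have distinct images. In $\widetilde S$, the incidence graph of combs and critical points is a tree. If two combs had the same image, there would be a Jordan curve in $\{\operatorname{Im}\widehat Z<0\}\cup\mathbb Z$ passing through an integer by two different sectors of $\{\operatorname{Im}\widehat Z<0\}$. Its interior would meet a sector where $\operatorname{Im}\widehat Z>0$, contrary to the maximum principle. ∎

## 3. Outline of the proof of the Main Theorem

**Definition.** Let $Q_T=\{|\operatorname{Re}\omega|<T,\ |\operatorname{Im}\omega|<T\}$ and
$$W(T,\delta)=\{\xi\in W:\ Z(\xi)\in Q_T,\ \operatorname{dist}(Z(\xi),\partial\Lambda_0)>\delta\}.$$
Let $S(T,\delta)\subset S$ consist of $0$ and the projection of $U\cup W(T,\delta)$. Put
$$V_T=S(T,\tfrac1{100}),\qquad V_T'=S(2T,0).$$

Both domains are simply connected. Indeed, the translates of $W(T,\delta)$ form a chain of simply connected domains with connected overlaps, and their union meets $U$ in a strip. If $d<\infty$, then $V_T\Subset V_T'$.

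A normalized map $\varphi$ on $V_T$ lifts to a univalent map $\widetilde\varphi:\widetilde V_T\to\mathbb C$ commuting with translation by $1$. We choose the lift for which $\widetilde\varphi-Z\to0$ at the upper end of $U$. Define
$$M(\varphi)=\sup\{|\widetilde\varphi(\xi)|:\ \xi\in W,\ |Z(\xi)|\le\tfrac14\},$$
$$\mathcal G_d(T)=\{P\circ\varphi^{-1}\in\mathcal F(P,V_T):\ M(\varphi)\le T/8\}.$$

**Proposition 3.1.** *There is an absolute integer $T_0$ such that, for each integer $T\ge T_0$, there is $\alpha_*(T)>0$ with the following property. If $2\le d\le\infty$, $h\in\mathcal G_d(T)$ and $\alpha\in\mathcal A(\alpha_*(T))$, then $\mathcal R_\alpha h=P\circ\psi^{-1}$, where $\psi$ is normalized on $V_T'$ and $M(\psi)\le T/16$.*

We set $\mathcal G_d=\mathcal G_d(T_0)$.

The proof pulls back the attracting Fatou coordinate in the logarithmic plane, and has two ingredients. First, the slits $I_n$ lie in forward invariant petals, so the pull-backs never meet them (§4). Second, $\widetilde\varphi$ compresses a region of size $T$ and height $\log T$ into one of size $O(\log T)$, so the pull-backs never leave $V_T$ (§5).

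Until §8.2, $f=P\circ\varphi^{-1}\in\mathcal F(P,V_T)$ and $\widetilde f=Z\circ\widetilde\varphi^{-1}$. We enlarge $T_0$ finitely many times without further mention.

## 4. Estimates on $F$

**Lemma 4.1.** *The map $F$ is defined and injective on $\{|w|\ge5.7\}$, and $|a-4|\le2.2$. There $|F(w)-w|\le8.6$. If $\operatorname{Re}w\ge5.7$, then $\operatorname{Re}(F(w)-w)\ge1.3$.*

*Proof.* Consider the subset $\{0\}\cup\gamma\cup\{\xi\in C:-\frac32<\operatorname{Re}Z<\frac12\}$ of $S$. Under $P$ it is a copy of $\mathbb C\setminus[1,\infty)$ with a half-plane attached to each side of the slit. The map
$$\rho(u)=1-\Big(\frac{1-u}{1+u}\Big)^4,\qquad u\in\mathbb D,$$
has the same description. So there is a conformal embedding $\iota:\mathbb D\to S$ with $\iota(0)=0$ and $P\circ\iota=\rho$. For $T\ge T_0$, the domain $V_T$ contains $\iota(\{|u|\le1/1.1\})$.

Hence $\widehat\varphi(\zeta)=8/\varphi(\iota(1/\zeta))=\zeta+c_0+\varphi_1(\zeta)$, with $\varphi_1(\infty)=0$, is univalent and zero-free on $\{|\zeta|>1.1\}$. By the one-quarter theorem its image contains $\{|w|>4.4\}$. Bieberbach's inequality, the area theorem and the growth theorem give
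$$|c_0|\le2.2,\qquad|\varphi_1(\zeta)|\le\frac{1.21}{\sqrt{|\zeta|^2-1.21}},\qquad|\widehat\varphi(\zeta)|\le\frac{(|\zeta|+1.1)^2}{|\zeta|}.$$

If $|w|\ge5.7$, then $w=\widehat\varphi(\zeta)$ with $|\zeta|>3$, and so $|\varphi_1(\zeta)|<\frac12$. Put $J=\zeta+1/\zeta$, so that $|J|>\frac83$. Then
$$F(w)=\frac8{\rho(1/\zeta)}=J+4+\frac4J,\qquad F(w)-w=4-c_0+\frac1\zeta+\frac4J-\varphi_1(\zeta).$$
This gives injectivity, $a=4-c_0$ and the bound $8.6$. If $\operatorname{Re}w\ge5.7$, then $\operatorname{Re}\zeta>0$. So $1/\zeta$ and $4/J$ have positive real part, which gives the last bound. ∎

In particular the orbit of $w=8$ is attracted to $\infty$, and $f''(0)=-a/4$ satisfies $|f''(0)+1|\le0.55$. The maps $\widehat\varphi$ range over one compact family, so the constant $L$ of Theorem 2.1 is absolute. We take it to be a large integer.

Define
$$H=\{|\operatorname{Re}\omega|<\tfrac14,\ \operatorname{Re}w(\omega)>6\},\qquad X=\mathbb C\setminus(H+\mathbb Z),\qquad Y=X\cup H.$$
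The set $H$ is invariant under upward translations. It contains the $0.03$-neighborhood of $I_0$, because $e^{-0.06\pi}\cos(0.06\pi)>\frac34$. Thus $X\subset\Lambda$ and $Y\subset\Lambda_0$, each at distance at least $0.03$ from the boundary. Both are invariant under downward translations.

**Lemma 4.2.** (a) *Suppose that $\xi\in U$ and $\operatorname{Im}Z(\xi)\ge1$, or that $\xi\in\widetilde V_T$ and $\operatorname{Im}\widetilde\varphi(\xi)\ge1$. Then $\xi\in U$ and $|\widetilde\varphi(\xi)-Z(\xi)|<0.01$.*

(b) *$\widetilde f(\overline H)\subset H$. Consequently $\widetilde f^{-1}(Y)\subset Y$ and $\widetilde f^{-1}(X)\subset\operatorname{int}X$.*

*Proof.* (a) The map $\phi=\varphi\circ P^{-1}$, using the branch onto $U/\mathbb Z\cup\{0\}$, is univalent on $\mathbb D$ and tangent to the identity. On $\{|z|\le0.01\}$ it satisfies $|\log(\phi(z)/z)|\le3|z|$, and the image of this disk contains $\{|z|\le e^{-2\pi}\}$. Now use the injectivity of $\varphi$.

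(b) By Lemma 4.1, the connected set $\overline H$ is mapped into some $H+n$. By (a), $n=0$. The consequences follow because $\widetilde f$ commutes with integer translations. ∎

## 5. Estimates on $\varphi$

Let $B(R,t)=\{|\operatorname{Re}\omega|\le R,\ -R\le\operatorname{Im}\omega\le t\}$.

**Lemma 5.1.** *There is an absolute constant $A$ with the following property. Let $2\le R\le T/4$ and $1\le t\le R$. If $\xi\in W$ and $Z(\xi)\in Y\cap B(R,t)$, then $\xi\in\widetilde V_T$ and*
$$|\widetilde\varphi(\xi)|\le M(\varphi)+A(t+\log R).$$
*If $\xi\in C$ and $Z(\xi)\in X$, the term $M(\varphi)$ can be omitted.*

*Proof.* Clearly $\xi\in W(T,\frac1{100})$. Let $\beta$ be a branch of $Z^{-1}$ on a disk $\mathbb D(\omega,r)$, with values in $W(T,\frac1{100})$. Assume that $r\le\frac12$ or that the disk lies in the lower half-plane.

The image of $\beta$ contains no pair $\eta,\eta+1$; in the second case this is because it lies in one comb. So the image of $\widetilde\varphi\circ\beta$ contains no disk of radius greater than $\frac12$. The one-quarter theorem gives
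$$|(\widetilde\varphi\circ\beta)'(\omega)|\le2/r.\tag{5.1}$$

From $Z(\xi)$, move down to height $-R$, then horizontally to the imaginary axis, then up. Stop on first meeting $\{|\omega|\le\frac14\}$. This path lies in $Y$. At heights at least $-1$, apply (5.1) with $r=0.01$; this part of the path has length at most $t+2$. At height $-y\le-1$, apply it with $r=y/2$. Integration along the lifted path gives the first estimate.

For the second estimate, move horizontally to $\operatorname{Re}\omega=-\frac12$ instead, and then up to $-\frac12+i$. The lifted path stays in $C$, and $|\widetilde\varphi|\le2$ at its endpoint by Lemma 4.2(a). ∎

**Lemma 5.2.** *If $d<\infty$, then $M(\varphi)\le A'\log d$ for an absolute constant $A'$.*

*Proof.* Put $r=2^{-1/d}$. On $\{|s|<r\}$ we have $|Z|<\frac12$, so the argument for (5.1) gives $|\widetilde\varphi'(s)|\le2/(r-|s|)$. The oscillation of $\widetilde\varphi$ on $\{|s|\le r^2\}=\{|Z|\le\frac14\}$ is therefore at most $4\log\frac1{1-r}\le4\log(2d)$. This set contains the point of $C$ over $-i/4$, where Lemma 5.1 gives an absolute bound. ∎

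## 6. Repelling Fatou coordinate

Put $g=\widetilde\varphi\circ(Z|_C)^{-1}$, a branch of $\widetilde f^{-1}$, and
$$K_T=X\cap B(T/4,\log T),\qquad X_T=K_T\cup\{\omega\in X:-1<\operatorname{Re}\omega<0,\ \operatorname{Im}\omega>0\}.$$

Everything in this section depends only on the restriction of $\varphi$ to $V_T\cap(\{0\}\cup\gamma\cup C)$. This domain is independent of $d$, and the normalized maps on it form a compact family. All appeals to compactness below refer to this family.

**Lemma 6.1.** (a) *$g(X_T)\subset\operatorname{int}X_T$. If $\omega\in X_T$ and $\operatorname{Im}g(\omega)\ge1$, then $\omega$ and $g(\omega)$ lie in $\{-1<\operatorname{Re}<0,\ \operatorname{Im}>0\}$.*

(b) *There is $n_0=n_0(T)$ such that $w(g^n(K_T))\subset\mathcal P$ for $n\ge n_0$. Hence $\Psi=\Phi_{rep}\circ w\circ g^n+n$, with $n$ large, is defined on $X_T$ and satisfies $\Psi\circ g=\Psi-1$. On $K_T$ it is bounded in terms of $T$.*

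(c) *$|\Psi|\le A_1\log T$ on $K_T\cap\{\operatorname{Im}\omega\le L\}$, for an absolute constant $A_1$.*

*Proof.* (a) By Lemma 4.2(b), $g(\omega)\in\operatorname{int}X$. Suppose that $\omega\notin K_T$ or that $\operatorname{Im}g(\omega)\ge1$. By Lemma 4.2(a), $(Z|_C)^{-1}(\omega)\in U$ and $|g(\omega)-\omega|<0.01$. Since $\omega$ is at distance at least $0.03$ from the slits, both points lie in the stated half-strip. In the remaining case, $\operatorname{Im}g(\omega)<1$ and $|g(\omega)|\le2A\log T<T/4$ by Lemma 5.1.

(b) The functions $\operatorname{Exp}\circ g^n$ are uniformly bounded on the connected open set $\operatorname{int}X_T$. They tend to $0$ on a non-empty open subset, namely near the lift of the repelling axis. By Vitali's theorem and (a), they tend to $0$ on all of $X_T$. So every orbit enters $\mathcal P$ and stays there. Uniformity follows from compactness.

(c) Fix an absolute $T_1$ for which (a) and (b) hold, such that $\log T_1\ge L$ and $A(L+\log R)\le R/2$ for $R\ge T_1/4$. We may assume $T\ge T_1$. On $K_{T_1}$, the function $\Psi$ has an absolute bound.

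Let $\omega\in K_T\setminus K_{T_1}$ with $\operatorname{Im}\omega\le L$, and put $R=\max(|\operatorname{Re}\omega|,-\operatorname{Im}\omega)>T_1/4$. Then $|g(\omega)|\le R/2$ by Lemma 5.1, and $\operatorname{Im}g(\omega)<1$ by (a). So the orbit of $\omega$ reaches $K_{T_1}$ within $\log_2T$ steps. ∎

## 7. Pulling back the attracting Fatou coordinate

From now on assume $M(\varphi)\le T/8$. Let $\widetilde\chi$ be the lift of $\chi$ with $w\circ\widetilde\chi=\chi$ and $\widetilde\chi(k+1)=\widetilde f^k(0)$ for $k\ge L$. We have $|a-4|\le2.2$, and $|\arg(\chi(\omega)/\omega)|<0.7$ by Theorem 2.1(a). So on $\Pi$,
$$|\chi(\omega)|\le7|\omega|,\qquad\operatorname{Im}\widetilde\chi\ge2,\qquad|\operatorname{Re}\widetilde\chi|<\tfrac34,\tag{7.1}$$
$$\operatorname{Re}\widetilde\chi(\omega)\cdot\operatorname{Im}\omega<0\quad\text{if }\operatorname{Re}\omega<0.\tag{7.2}$$
In particular $\widetilde\chi(\Pi)\subset Y$. Put
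$$D=\Lambda_0\cap Q_{2T},\qquad W'=W(2T,0),\qquad\Omega=W'\cap U\cap\{\operatorname{Im}Z>L\}.$$

**Lemma 7.1.** *There are holomorphic maps $\theta_n:W'\to Y$, $n\in\mathbb Z$, such that:*

(a) *$\widetilde f\circ\theta_n=\theta_{n+1}$;*

(b) *$\theta_n=\widetilde\chi(Z+n)$ on $\Omega$ for all $n$, and on $W'$ for $n\ge3T$;*

(c) *$\theta_{-40T}(W')\subset K_T$, and $\theta_{n-1}=g\circ\theta_n$ for $n\le-40T$.*

*Proof.* Define $\theta_n$ by (b) for $n\ge3T$, and write $w_n=w\circ\theta_n$. By (7.1), $|w_{3T}|<38T$. Whenever (a) holds, Lemma 4.1 gives
$$|w_n|\le\max(6,\ |w_{n+1}|+9).\tag{7.3}$$
So for $-40T\le n\le3T$ we will have $|w_n|\le425T$, and hence $\operatorname{Im}\theta_n\le\log T$.

We construct $\theta_n$ in this range by downward induction, with values in $Y\cap B(T/4,\log T)$. Suppose $\theta_{n+1}$ has been constructed.

If $\theta_{n+1}(\xi)=0$, applying $\widetilde f^k$ with $k$ large gives $\widetilde\chi(Z(\xi)+n+1+k)=\widetilde\chi(1+k)$. Hence $Z(\xi)=-n$. The only integer in $\Lambda_0$ is $0$. So $n=0$, $d<\infty$, and $\xi$ is the critical point of $Z$. Since $\widetilde f^k$ is locally injective at $0$, this zero has order $d$.

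As $W'$ is simply connected, $\theta_{n+1}$ therefore has a holomorphic $d$-th root, or a logarithm if $d=\infty$. In other words, there is
$$\kappa_n:W'\to W\quad\text{with}\quad Z\circ\kappa_n=\theta_{n+1}.$$
By Lemma 4.2(a) and (7.1), $\widetilde\varphi^{-1}(\widetilde\chi(Z+n))$ is such a lift on $\Omega$, with values in $U\cap W$. We choose $\kappa_n$ to extend it.

By Lemma 5.1, $\theta_n=\widetilde\varphi\circ\kappa_n$ is defined and $|\theta_n|\le T/8+2A\log T<T/4$. By Lemma 4.2(b), it takes values in $Y$. This completes the induction.

If $\theta_{-40T}(\xi)\in H$, Lemma 4.1 would give $\operatorname{Re}w_{3T}(\xi)>43T$, which is false. So $\theta_{-40T}(W')\subset K_T$, and by Lemma 6.1(a) we can define the remaining maps by (c). For $n\le-40T$, the set $\widetilde\chi(Z(\Omega)+n)$ lies in $\{-1<\operatorname{Re}<0\}$ by (7.2). There $g$ is the local inverse of $\widetilde f$, so (b) persists. ∎

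The set $W'\cap(W'+1)$ is connected and contains $\Omega\cap(\Omega+1)$. By (b) and the identity theorem,
$$\theta_n(\xi)=\theta_{n+1}(\xi-1)\qquad\text{for }\xi\in W'\cap(W'+1).\tag{7.4}$$

**Lemma 7.2.** *For $n\ge1$ we have $\theta_n=\chi_n\circ Z$, with $\chi_n$ univalent on $D$. The map $\theta_0$ is injective.*

*Proof.* Suppose that $\theta_{n+1}=\chi_{n+1}\circ Z$, with $\chi_{n+1}$ holomorphic and zero-free on $D$. Since $D$ is simply connected, $\kappa_n$ factors through $Z$, and so $\theta_n=\chi_n\circ Z$. (If $d=\infty$, the bounded function $\chi_n$ extends over $0$.) For large $k$ we have $\widetilde f^k\circ\chi_n=\widetilde\chi(\cdot+n+k)$. Hence $\chi_n$ is univalent, and it can vanish only if $n=1$, at the point $0$. Downward induction from $n=3T$ proves the first assertion.

We claim that $\chi_1(0)=0$. Otherwise the induction continues down to $n=-40T-1$. By (7.4) and the identity theorem, $\chi_n=\widetilde\chi(\cdot+n)$ on the rectangle $D\cap\{\operatorname{Im}\omega<-L\}$ for all these $n$. For $n=-40T-1$, (7.1) and (7.2) then give values of $\theta_n$ with imaginary part at least $2$ and positive real part. This contradicts Lemmas 7.1(c) and 6.1(a).

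Thus $\chi_1(\omega)/\omega$ is holomorphic and zero-free on $D$, and
$$\kappa_0(s)=s\Big(\frac{\chi_1(Z)}Z\Big)^{1/d}\quad(d<\infty),\qquad\kappa_0(s)=s+\log\frac{\chi_1(Z)}Z\quad(d=\infty),$$
where the root and the logarithm are single-valued functions of $Z$. If $\kappa_0(s)=\kappa_0(s')$, then $Z(s)=Z(s')$ by the univalence of $\chi_1$, and these formulas give $s=s'$. So $\theta_0=\widetilde\varphi\circ\kappa_0$ is injective. ∎

## 8. Proof of Proposition 3.1

### 8.1. The parabolic case

On $W'$ define
$$\widetilde\psi=\Psi\circ\theta_{-40T}+40T=\Phi_{rep}\circ w_{-n}+n\qquad(n\text{ large}).$$
On $\Omega$ this equals $G\circ Z$. By (7.4), $\widetilde\psi$ extends to the translates of $W'$ so as to commute with translation. We extend it by $G\circ Z$ to $U\cap\{\operatorname{Im}Z>L\}$. It is now holomorphic on $\widetilde V_T'$, and $E_f\circ\widetilde\psi=Z$ by Lemma 7.1. It descends to a map $\psi$ on $V_T'$ with
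$$\psi(0)=0,\qquad\psi'(0)=P'(0),\qquad\mathcal R_0f\circ\psi=P.$$

*Injectivity.* Suppose $\widetilde\psi(\xi)=\widetilde\psi(\xi')$. Then $Z(\xi)=Z(\xi')=:\omega$. Since $\widetilde\psi$ is open, it suffices to treat the case $\omega\in\Lambda$. If $\operatorname{Im}\omega\ge2T$, both points lie in $U$ and coincide.

Otherwise, after translating and possibly exchanging the points, $\xi'\in W'$ and $\xi\in W'+k$ with $k\ge0$. By the injectivity of $\Phi_{rep}$, the difference $\theta_n(\xi')-\theta_{n+k}(\xi-k)$ is an integer for very negative $n$. This integer is independent of $n$ by Lemma 7.1(a), and it vanishes for $n\ge3T$. Hence
$$\theta_0(\xi')=\theta_k(\xi-k).$$

If $k=0$, Lemma 7.2 gives $\xi=\xi'$. If $k\ge1$, then $\omega\in Q_{2T}+j$ for all $0\le j\le k$. Let $\xi''$ be the point of $C'$ over $\omega$, so that $\xi''\in W'\cap(W'+1)$. By (7.4),
$$\theta_0(\xi'')=\chi_1(\omega-1)=\dots=\chi_k(\omega-k)=\theta_0(\xi').$$
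So $\xi'=\xi''\in W'+1$. Translating both points by $-1$ lowers $k$ by one, and induction gives $\xi=\xi'$. Thus $\psi$ is normalized.

*The bound on $M(\psi)$.* The set $\Sigma=\{\xi\in W:|\operatorname{Re}Z|<1,\ |\operatorname{Im}Z|<L+1\}$ is connected, meets $\Omega$, and contains $W\cap\{|Z|\le\frac14\}$. On it, $\theta_{L+2}=\widetilde\chi(Z+L+2)$, so $|w_{L+2}|\le20L$. As in Lemma 7.1, it follows that $\theta_n(\Sigma)\subset X$ for $n\le-20L$. By (7.3), $\operatorname{Im}\theta_{-20L}\le L$ on $\Sigma$.

For $-40T<n\le-20L$, the connected set $\kappa_{n-1}(\Sigma)$ therefore lies in a single comb. By (7.2) on $\Sigma\cap\Omega$, this comb is $C$. Hence $\widetilde\psi=\Psi\circ\theta_{-20L}+20L$ on $\Sigma$, and Lemma 6.1(c) gives
$$M(\psi)\le A_1\log T+20L\le T/32 .$$

### 8.2. The near-parabolic case

Fix $T$, and let $h=P\circ\varphi^{-1}\in\mathcal G_d(T)$ and $f(z)=h(e^{2\pi i\alpha}z)$. Then $\widetilde\varphi$ is replaced by $\widetilde\varphi-\alpha$, so that
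$$F_f(w)=F_h(e^{-2\pi i\alpha}w),\qquad g_f=g_h-\alpha.$$
Choose $b=b(T)$ with $|\Psi_h|+40T+1<b$ on $K_T$. Fix $N=N(T)$ large compared with $T$, $b$ and $n_0$.

We repeat §7 and §8.1 for the indices $|n|\le N$ only. The ingredients persist for $\alpha\in\mathcal A(\alpha_*(T))$, with $\alpha_*(T)$ independent of $d$ and $\varphi$, for the following reasons.

1. The bounds in Lemmas 4.2(a) and 5.1 change by at most $|\alpha|$, and they were used with room to spare. The last assertion of Lemma 6.1(a) follows from Lemma 4.2(a) alone.

2. On any prescribed bounded part of $\{|w|\ge6\}$, Lemma 4.1 gives $|F_f(w)-w|<9$, and also $\operatorname{Re}(F_f(w)-w)>1$ where $\operatorname{Re}w\ge6$. Moreover $|F_f(w)|\ge|w|/2-9$ on all of $\{|w|\ge6\}$. Thus (7.3) persists and the $w_n$ stay in a prescribed bounded set. Lemma 4.2(b) holds at all points of that set.

3. The maps $\chi$ and $\Phi_{rep}$ are used only on prescribed compact sets, where Theorem 2.1(d) applies.

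4. By Lemma 6.1(a) and compactness, $g_f^n\to g_h^n$ uniformly on $K_T$ for $n\le N$. So $\Psi_f=\Phi_{rep}\circ w\circ g_f^{n_0}+n_0$ is defined on $K_T$ and differs from $\Psi_h$ by less than $1$.

We obtain the maps $\theta_n$, Lemma 7.2, and a map $\widetilde\psi$ on $\widetilde V_T'$. It satisfies $|\widetilde\psi|<b$ on $W'$, and $M(\psi)\le T/32+1\le T/16$.

It remains to check that the proof of injectivity involves only $|n|\le N$. Let $\widetilde\psi(\xi)=\widetilde\psi(\xi')$. If both points lie in $U\cap\{\operatorname{Im}Z>L\}$, they coincide because $G$ is univalent. Otherwise we may assume $\xi'\in W'$. Then either $\xi\in W'+k$ with $|k|<2b$, or $\xi\in U$ with $Z(\xi)$ bounded in terms of $T$.

In both cases the two orbits pass from a prescribed compact part of $\mathcal P$ to a prescribed compact part of the attracting petal in boundedly many steps. The Fatou coordinates are injective on those sets. So the orbits coincide and $Z(\xi)=Z(\xi')$, and the argument of §8.1 applies. This proves Proposition 3.1. ∎

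## 9. Proofs of the Main Theorem, Theorem 1.2 and the Corollary

*Proof of the Main Theorem.* Take $T=2^jT_0\ge8A'\log d$. By Lemma 5.2, $\mathcal F(P,V_T)=\mathcal G_d(T)$. By Lemma 2.2 we may regard $V_T\Subset V_T'$ as plane domains, with $P=P_d$. Let $V\Subset V'$ be the images of two large concentric disks under a Riemann map of $V_T'$ centered at $0$, chosen so that $V_T\subset V$. Proposition 3.1 gives the invariance, and Lemma 4.1 gives the bound on $f''(0)$. ∎

*Proof of Theorem 1.2.* Invariance is Proposition 3.1 with $T=T_0$. The same proposition gives $\mathcal R_0(\mathcal G_d(2T))\subset\mathcal G_d(T)$ for $T\ge T_0$. Hence $\mathcal R_0^j$ maps $\mathcal G_d(2^jT_0)$ into $\mathcal G_d$, which settles all finite $d$.

For $d=\infty$ it now suffices to find a normalized $\varphi$ on $S$ with $M(\varphi)<\infty$. The surface $S$ extends across its slits, so it is hyperbolic. Let $\varphi$ be its normalized Riemann map onto a round disk.

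The reflection $\omega\mapsto-\bar\omega$ lifts to an involution of $S$ that fixes the line $\ell=C\cap\{\operatorname{Re}Z=-\frac12\}$ pointwise. So $\varphi(\ell)$ is a radius. The connected set $W\cap\{|Z|\le\frac14\}$ avoids the translates of $\ell$, so $\operatorname{Re}\widetilde\varphi$ is bounded on it. There $\operatorname{Im}\widetilde\varphi$ is bounded below because $\varphi$ is bounded, and bounded above by Lemma 4.2(a). ∎

The Corollary is a case of the next lemma. It is a version of the contraction theorem of [IS08], with the Earle–Hamilton theorem in place of Teichmüller theory.

**Lemma 9.1.** *Let $q$ be holomorphic on $V'$ with a simple zero at $0$, where $0\in V\Subset V'$ are simply connected. Suppose $\mathcal R_0$ is defined on $\mathcal F(q,V)$ and maps it into $\mathcal F(q,V')$. Then there are $c>0$, $\lambda<1$ and $\varphi_*$ such that every orbit $\mathcal R_0^nf=q\circ\varphi_n^{-1}$ satisfies $\sup_V|\varphi_n-\varphi_*|\le c\lambda^n$ for $n\ge1$. The map $q\circ\varphi_*^{-1}$ is fixed by $\mathcal R_0$.*

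*Proof.* After shrinking $V'$, enlarging $V$ and changing coordinates, we may assume $V'=\mathbb D$ and $V=r\mathbb D$. Consider the affine Banach space of holomorphic maps on $V$ with $\varphi(0)=0$, $\varphi'(0)=q'(0)$ and bounded derivative, with the norm $\sup|\varphi'|$.

The restrictions of the normalized maps on $\mathbb D$ form a compact connected set $\mathcal K$ of uniformly bi-Lipschitz maps. So a small $\varepsilon$-neighborhood $\mathcal O$ of $\mathcal K$ is a bounded domain consisting of univalent maps. The operator $\mathcal R_0$ induces a map $\mathcal O\to\mathcal K$, which is holomorphic by Theorem 2.1(c) and Vitali's theorem.

The Earle–Hamilton theorem [EH70] states that a holomorphic self-map of a bounded domain in a Banach space, whose image is at positive distance from the complement, has a unique fixed point and strictly contracts the Carathéodory–Reiffen metric. That metric dominates a multiple of the norm and is bounded on $\mathcal K$. ∎

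## 10. Polynomials and the case of infinite degree

For $d<\infty$ let $p_d(z)=1-(1-z/d)^d$. Let $q_d$ be $\mathcal R_0p_d$, extended along orbits, on the component $\mathcal U_d$ of its domain that contains $0$. Define $q_\infty$ and $\mathcal U_\infty$ in the same way from $p_\infty(z)=1-e^{-z}$.

We quote the invariance of the full covering structure ([Shi00, LY14] for $d=2$; [Che22, §1] in general).

**Theorem 10.1.** *Let $d<\infty$. Suppose that $f$ has a non-degenerate 1-parabolic point at $0$. Suppose also that on the immediate basin $f$ is proper and has a single critical point, of local degree $d$, with critical value $1$. Then the extended renormalization $\mathcal R_0f$ belongs to $\mathcal F(q_d,\mathcal U_d)$. Every map in $\mathcal F(q_d,\mathcal U_d)$ satisfies these hypotheses.*

The entire map $P_d(z/P_d'(0))$ satisfies the hypotheses, since its only singular values are $0$ and the critical value $1$. It also restricts to a member of $\mathcal F_d$. Comparing Theorem 10.1 with the Main Theorem gives a univalent map $\jmath:V'\to\mathcal U_d$ with $\jmath(0)=0$ and $q_d\circ\jmath=P_d$.

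So every map in $\mathcal F(q_d,\mathcal U_d)$, including $\mathcal R_0p_d$, restricts to a member of $\mathcal F_d$. The same holds if $\mathcal U_d$ is replaced by any subdomain containing the compact set $\jmath(\overline V)$. This gives the inclusion of Chéritat's classes stated in §1.2.

*Proof of Theorem 1.1.* Suppose such domains $V\Subset V'\subset\mathcal U_\infty$ exist. We have $p_d\to p_\infty$ locally uniformly. By Theorem 2.1(c), $q_d\to q_\infty$ uniformly on a neighborhood of $\overline V$.

Since $p_\infty$ has no critical point, neither has $q_\infty$. So for all large $d$ there is a univalent map $\iota_d:V\to\mathcal U_d$, close to the identity, with $\iota_d(0)=0$ and $q_d\circ\iota_d=q_\infty$. Hence every map in $\mathcal F(q_d,\mathcal U_d)$ restricts to a member of $\mathcal F(q_\infty,V)$.

By Theorem 10.1, this applies to all the iterates $\mathcal R_0^nq_d$. Lemma 9.1 then shows that, for large $d$, the germs $\mathcal R_0^nq_d$ and $\mathcal R_0^nq_{d+1}$ have the same limit $f_*$ as $n\to\infty$. By the Corollary, $f_*$ is the germ of a map in $\mathcal F_d$ and also of a map in $\mathcal F_{d+1}$.

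For a map in $\mathcal F_d$, the inverse germ at $0$, continued along $[0,1)$, has a branch point of order exactly $d$ at $1$. So this order would equal both $d$ and $d+1$, a contradiction. ∎

## 11. Remarks on the constants

The truncation parameter in the Main Theorem is $T=O(\log d)$. We have not computed $T_0$ or $\alpha_*$. For $d=2,3$ we do not claim that $\mathcal F_d$ contains the classes of [IS08] and [Yan15].

For $d=\infty$ the condition $M(\varphi)<\infty$ is a real restriction, and we do not show that the renormalizations of $1-e^{-z}$ satisfy it. Thus Theorem 1.2 gives no bounds for the exponential family itself. By Theorem 1.1, such bounds cannot come from an invariant class defined by a relatively compact part of its covering structure.
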